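\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\mc}{\mathcal}
\newcommand{\mo}{\mathcal O}
\newcommand{\Ov}{\widehat{\mathcal O}^{\mathrm{vir}}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title{Wall-crossing and $K$-theoretic stable pairs\\ on crepant resolutions of $\C^4/G$}
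\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the formula conjectured by Cao--Kool--Monavari \cite[Conjecture 1.1]{CKM} for the $K$-theoretic stable pair invariants of the Calabi--Yau fourfold $G\text{-}\Hilb(\C^4)$. Here $G$ is any finite subgroup of $\SU(2)$ or $\SO(3)$, abelian or not. All coefficients in the formula are given explicitly by the root system of $G$.
\end{abstract}

\section{Introduction}

Let $G$ be a finite subgroup of $\SU(2)$ or $\SO(3)$, acting on the first two or three coordinates of $\C^4$. Up to conjugacy, these are the finite subgroups of $\SU(4)$ all of whose elements have age at most one \cite{CKM}. The $G$-Hilbert scheme $X$ is a crepant resolution of $\C^4/G$. Its moduli spaces of stable pairs carry the twisted virtual structure sheaves of Oh--Thomas \cite{OT}. With Nekrasov's tautological insertion, these define invariants $P_{n,\beta}(y)$ and a partition function
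$$
Z^{\mathrm{PT}}(y,Q,q)=1+\sum_{\beta\neq0,\;n}P_{n,\beta}(y)\,Q^\beta q^n .
$$
Cao--Kool--Monavari conjectured that, for suitable orientations,
\begin{equation}\label{conj}
Z^{\mathrm{PT}}(y,Q,q)=\Exp\left(\sum_{\beta}\frac{-P_{1,\beta}(t_4)\,[y]\,Q^\beta}{[t_4]\,[y^{1/2}q]\,[y^{1/2}q^{-1}]}\right),
\end{equation}
where $[z]=z^{1/2}-z^{-1/2}$ and $t_4$ is the weight of the last coordinate. They proved this for the coefficients with $n=0,1$. For abelian $G$ they checked finitely many further coefficients by computer, using the toric vertex. For non-abelian $G$ the fourfold is not toric, and for the tetrahedral, octahedral and icosahedral groups the torus has dimension one.

In this paper we prove \eqref{conj} for every $G$, and we determine all $P_{1,\beta}$ (Theorem \ref{main}). The same argument gives a product formula for the orbifold $[\C^4/G]$, also for non-abelian $G$ (Theorem \ref{orb}).

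We recall the closest earlier results. For the threefold $G\text{-}\Hilb(\C^3)$, numerical curve counts were expressed through roots by Bryan--Gholampour \cite{BG}, using \cite{BoS}, and for $G\subset\SU(2)$ by Gholampour--Jiang \cite{GJ}. In $K$-theory, Hilbert schemes of points were treated by Okounkov \cite{Ok} for $\C^3$, by Thimm \cite{Thi} for $[\C^2/\mu_r]\times\C$, and by Kool--Rennemo \cite{KR} for $\C^4$. Liu \cite{Li} computed the cohomological invariants of $[\C^4/\Z_r]$. General wall-crossing formulas for Calabi--Yau fourfolds are established in \cite{Bo2,BKLT}, and work on $[\C^4/\Gamma]$ is announced in \cite{Bo2}. Such formulas involve invariants of semistable objects, which remain to be computed in each geometry. We do not use them.

Our proof has three ingredients. The first is the description of stable pairs as one chamber for framed modules, as in Nagao--Nakajima \cite{NN} and Cao--Toda \cite{CT}. The second is a wall-crossing formula in which the residue on a master space does not involve the framed part of a destabilized object, so that each wall contributes a scalar factor. Ohkawa \cite{Oh} obtained such a factorization for ADHM data by Mochizuki's method \cite{Mo}. See \cite{OS} for $K$-theory and \cite{Bo1} for points on fourfolds. We prove the version we need by abelianization \cite{Ma}. The third is the computation of these factors through non-commutative deformations of stable modules, an idea used for flops in \cite{DW,To}. For some subgroups of $\SO(3)$ this leads to a quiver with two loops, whose contribution we evaluate by an identity for $q$-ultraspherical functions.

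In \S\ref{sec:nota} we fix notation and outline the argument. The results are stated in \S\ref{sec:pairs}, and \S\ref{sec:redu} translates the moduli spaces into quiver moduli. Master spaces are treated in \S\ref{sec:mast} and obstruction theories in \S\ref{sec:obst}. In \S\ref{sec:dest} we describe the modules on a wall by loop quivers. The proofs are completed in \S\ref{sec:wall}.

\section{Notation and outline of the argument}\label{sec:nota}

\subsection{Equivariant $K$-theory}\label{subsec:K}

For a vector bundle $E$ we put $\Lambda(E)=\sum_k(-1)^k\wedge^kE$. The plethystic exponential is $\Exp(f)=\exp\sum_{k\ge1}\psi_k(f)/k$, where $\psi_k$ raises all variables to the $k$-th power. Weights are weights of functions, so a line with a coordinate of weight $t$ has $\chi(\mo)=1/(1-t)$.

All our spaces have proper torus fixed loci, and $\chi$ is defined by localization. We use rational coefficients and adjoin square roots of characters. A line bundle on a fixed component is a character times a unipotent class, so it has a canonical square root.

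We use two standard facts.
\begin{enumerate}
\item[(F1)] Suppose that the support of an equivariant sheaf has proper fixed locus for a subtorus $T'$. Then its Euler characteristic is regular at the generic point of $T'$, and restricts to the $T'$-equivariant Euler characteristic. This follows by localizing with respect to $T'$.
\item[(F2)] For a scheme $M$ with a $T$-equivariant perfect obstruction theory, put $\Ov=\mo^{\mathrm{vir}}\otimes K_{\mathrm{vir}}^{1/2}$. Then $\chi(M,\Ov)$ depends only on the projective scheme $M^T$ and the $K$-theory class of $T^{\mathrm{vir}}|_{M^T}$. This follows from virtual localization and Thomas's theorem \cite{Tho} that a virtual structure sheaf is determined by the scheme and the class of $T^{\mathrm{vir}}$.
\end{enumerate}

\subsection{Outline}

The McKay quiver of $G$ is symmetric. For any symmetric quiver, dimension vector $d$, framing vector $w$ and stability $\theta$, we define an integral $Z^\theta_d(y)$ over a smooth variety. For the McKay quiver and suitable $\theta$, it equals $P_{n,\beta}(y)$. We show that $Z_d^\theta(y)$ is the coefficient of $p^d$ in
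$$
\exp\sum_{\theta(e)<0}[y^{w\cdot e}]\,L_e\,p^e ,
$$
where $L_e$ does not depend on $\theta$, $w$ or $y$.

To compute $L_e$ we may therefore choose these three data freely. We take $y=t_4$, which gives invariants of a threefold, and we take $\theta$ close to the wall $e^\perp$. Only one stable module on this wall contributes, and its self-extensions have dimension at most two. This leaves three explicit sums.

\section{Stable pairs on $G\text{-}\Hilb(\C^4)$}\label{sec:pairs}

\subsection{The resolution and the torus action}

A cyclic subgroup of $\SO(3)$ is conjugate in $\GL_3$ to a subgroup of $\SU(2)$. So when we write $G\subset\SO(3)$, we assume that $G$ is not cyclic.

We have $X=Y\times\C$ with $Y=G\text{-}\Hilb(\C^3)$, and the fibres of $X\to\C^4/G$ have dimension at most one \cite{BG,CKM}. Let $\rho_i$ $(i\in I)$ be the irreducible representations of $G$, with $\rho_0$ trivial, and put $\delta=(\dim\rho_i)_{i\in I}$. The universal $G$-cluster gives a globally generated bundle $\mc R=\bigoplus\mc R_i\otimes\rho_i$ with $\mc R_0=\mo$. For $\beta\in H_2(X,\Z)$ we put $\beta_i=c_1(\mc R_i)\cdot\beta$.

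Let $T$ be a maximal torus of the centralizer of $G$ in $\GL_3$. We choose coordinates $x_1,x_2,x_3$ of weights $t_1,t_2,t_3$, with $x_3$ invariant if $G\subset\SU(2)$, and put
$$
\kappa=t_1t_2t_3,\qquad h(z)=\frac{[\kappa/z]}{[z]}.
$$
We let $T$ act on $x_4$ with weight $t_4=\kappa^{-1}$. The torus $T$ contains the scalar matrices, on which $t_1,t_2,t_3$ restrict to one character $t$. The \emph{degree} of a weight is the exponent of $t$ in its restriction to the scalars.

Let $P_n(X,\beta)$ be the moduli space of stable pairs $\mo_X\to F$ with $[F]=\beta$ and $\chi(F)=n$. Its $T$-fixed locus is proper. After a choice of orientation, the invariants of \cite{CKM} are
\begin{equation}\label{defP}
P_{n,\beta}(y)=\chi\Big(P_n(X,\beta),\ \Ov\otimes\Lambda(y^{-1}\mc V_0)\otimes\det(y^{-1}\mc V_0)^{-1/2}\Big).
\end{equation}
Here $\Ov$ is the class of \cite{OT}, and $\mc V_0$ has fibres $R\Gamma(F)$. The invariants for any subtorus with proper fixed loci are obtained by restricting characters.

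\subsection{Roots and curve classes}\label{subsec:root}

Put $\wh G=G$ if $G\subset\SU(2)$, and let $\wh G\subset\SU(2)$ be the double cover if $G\subset\SO(3)$. The irreducible representations of $\wh G$ are indexed by $I\sqcup J$, with $J=\emptyset$ in the first case. They are the vertices of an affine Dynkin diagram. Deleting the vertex $0$ gives a finite root system.

For $\beta\neq0$, let $\mu(\beta)$ be the number of roots $\alpha$ of this finite system with $\alpha_i=\beta_i$ for all $i\in I\setminus\{0\}$. If $\mu(\beta)>0$, these roots are all positive or all negative. We write $\beta>0$ in the first case. We attach to $\beta$ a list of weights $E_\beta$.

If $G\subset\SU(2)$ and $\mu(\beta)=1$, we put $E_\beta=\{t_3\}$. If $G\subset\SO(3)$, we will see that $\mu(\beta)\in\{0,1,2,4,8\}$, and we put
$$
\begin{array}{c|cccc}
\mu(\beta)&1&2&4&8\\ \hline
E_\beta&\{\tau^2\}&\emptyset&\{\tau\}&\{\tau,\ (\kappa/\tau)^{1/2}\}
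\end{array}
$$
Here $\tau$ is the weight of the coordinate on the axis of a rotation $g\in G\setminus\{1\}$ with $\sum_i\beta_i\tr\rho_i(g)\neq0$. Unless $G$ is dihedral (including $\Z_2\times\Z_2$), the torus $T$ consists of scalars and $\tau=t$. For dihedral $G$, the proof of Lemma \ref{weights} shows that the table does not depend on $g$.

We define
$$
\Omega_\beta=\frac1{[\kappa]}\prod_{a\in E_\beta}h(a)\quad\text{if }\mu(\beta)>0,\qquad \Omega_\beta=0\quad\text{if }\mu(\beta)=0 .
$$
For $G\subset\SO(3)$ and $\mu(\beta)=2^m$, the restriction of $\Omega_\beta$ to the scalars is $(t^{1/2}+t^{-1/2})^{m-1}/[t^3]$.

\subsection{Main result}

\begin{thm}\label{main}
For every finite subgroup $G$ of $\SU(2)$ or $\SO(3)$, there are orientations such that
$$
Z^{\mathrm{PT}}(y,Q,q)=\Exp\left(\sum_{\beta>0}\sum_{n\ge1}\Omega_\beta\,[y^n]\,Q^\beta q^n\right).
$$
\end{thm}

The coefficient of $q$ gives $P_{1,\beta}(y)=[y]\,\Omega_\beta$ for $\beta>0$, and $P_{1,\beta}=0$ for all other $\beta$. Since
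$$
\sum_{n\ge1}[y^n]q^n=\frac{-[y]}{[y^{1/2}q]\,[y^{1/2}q^{-1}]},
$$
the theorem proves \eqref{conj}.

For example, let $G$ be the dihedral group of order six. The root system is $D_5$, and $t_1=t_2$. If $Q_1$ and $Q_2$ correspond to the sign representation and the two-dimensional representation, then
$$
[\kappa]\sum_{\beta>0}\Omega_\beta Q^\beta=Q_1+Q_1Q_2^2+h(t_1)Q_1Q_2+h(t_1)h(t_3)Q_2+h(t_3^2)Q_2^2 .
$$

\subsection{Application to the orbifold}

For $d\in\N^I$, consider the Hilbert scheme of $G$-invariant subschemes $S\subset\C^4$ with $H^0(\mo_S)\cong\bigoplus\rho_i^{d_i}$. Its $T$-fixed points are supported at the origin, so the fixed locus is proper even if $G$ is not abelian. Formula \eqref{defP}, with $\mc V_0=H^0(\mo_S)^G$, defines invariants $I_d(y)$. We write
\begin{equation}\label{var}
p^d=Q^\beta q^n\qquad\text{when }d_i=n\delta_i+\beta_i\text{ for all }i\in I,
\end{equation}
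and we put
$$
\Omega_0=\frac1{[\kappa]}\,\chi\Big(Y,\ \kappa^{1/2}(T^*_Y-T_Y)+(\kappa^{-1/2}-\kappa^{3/2})\mo_Y\Big).
$$

\begin{thm}\label{orb}
There are orientations such that
$$
\sum_dI_d(y)\,p^d=\Exp\left(\sum_{n\ge1}[y^n]q^n\Big(\Omega_0+\sum_{\beta>0}\Omega_\beta\,(Q^\beta+Q^{-\beta})\Big)\right).
$$
The factor containing $\Omega_0$ is the corresponding series for the Hilbert schemes of points on $X$.
\end{thm}

Hence the crepant resolution correspondence \cite[Conjecture 1.2]{CKM}, which was formulated for abelian groups, holds for all our groups.

\section{Reduction to quiver moduli}\label{sec:redu}

\subsection{Framed representations of symmetric quivers}\label{subsec:quiv}

Let $\Gamma$ be a quiver with vertex set $I$. We assume that it is symmetric, that is, it has as many arrows $i\to j$ as arrows $j\to i$. Its Euler form $\langle d,e\rangle$ is then symmetric. Each arrow $a$ is given a $T$-weight $t_a$ of positive degree.

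Let $\wt\Gamma$ be obtained from $\Gamma$ by adding a loop $x_4$ of weight $t_4$ at each vertex. Unless we say otherwise, $t_4$ is now an independent variable, the character of a second factor in $\wt T=T\times\C^*$.

Fix $T$-modules $W_i$ of dimensions $w_i$. A \emph{framed representation} is a representation $V$ with linear maps $\iota_i\colon W_i\to V_i$. We call $\theta\in\mathbb R^I$ \emph{generic} for $d$ if $\theta(e)\neq0$ whenever $0\ne e\le d$ in $\N^I$.

\begin{defn}\label{stab}
A framed representation is $\theta$-stable if
\begin{enumerate}
\item[\textup{(a)}] $\theta(V')<0$ for every non-zero subrepresentation $V'$ of $V$, and
\item[\textup{(b)}] $\theta(V'')>0$ for every non-zero quotient $V''$ of $V$ in which $\iota$ becomes zero.
\end{enumerate}
\end{defn}

For generic $\theta$, let $N^\theta_d$ and $\wt N_d^\theta$ be the moduli spaces for $\Gamma$ and $\wt\Gamma$. They are smooth GIT quotients by $K=\prod\GL(d_i)$. They are projective over affine quotients that the torus contracts to a point, so their fixed loci are proper. From the tautological bundles $\mc V_i$ we form
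$$
\mc A=\bigoplus_{a\colon i\to j\text{ in }\Gamma}t_a\Hom(\mc V_j,\mc V_i),\qquad
\mc B=\bigoplus_i\Hom(\mc V_i,W_i),\qquad
\mc C=\bigoplus_i\End(\mc V_i).
$$
The cotangent bundles of $N_d^\theta$ and $\wt N^\theta_d$ have classes $\mc A+\mc B-\mc C$ and $\mc A+\mc B+t_4\mc C-\mc C$. We define
\begin{equation}\label{defZ}
Z^\theta_d(y)=(-t_4^{1/2})^{\langle d,d\rangle}\,y^{-w\cdot d/2}\ \chi\big(\wt N^\theta_d,\ \Lambda(t_4\mc A\oplus y\mc B)\big).
\end{equation}

\subsection{Reduction to dimension three}

\begin{lem}\label{red}
Put $N=N_d^\theta$. We have
$$
Z^\theta_d(t_4)=(-1)^{\langle d,d\rangle}\,t_4^{-\dim N/2}\,\chi\big(N,\Lambda(t_4T^*_N)\big).
$$
Let $\Crit\subset N$ be the critical locus of any potential of weight $\kappa$, possibly zero, with its symmetric obstruction theory. At $t_4=\kappa^{-1}$ we have $Z^\theta_d(t_4)=(-1)^{w\cdot d}\chi(\Crit,\Ov)$.
\end{lem}

\proof
The class $\Lambda(t_4\mc A\oplus t_4\mc B)$ is the Koszul complex of the section $\big(([x_4,x_a])_a,\ x_4\iota\big)$. At a zero of this section, the image of $x_4$ is both a subrepresentation and a quotient in which $\iota$ vanishes. So $x_4=0$ by stability.

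The zero locus therefore lies in the open set where $(x_a,\iota)$ is stable for $\Gamma$. This set is the total space of $t_4^{-1}\mc C$ over $N$. There the section is the inclusion of the subbundle $t_4^{-1}\mc C\to t_4^{-1}(\mc A\oplus\mc B)^\vee$, with cokernel $t_4^{-1}T_N$. This proves the first formula.

The push-forward of $\Ov$ to $N$ is
$$
\kappa^{-\dim N/2}K_N\otimes\Lambda(\kappa T_N)=(-\kappa^{1/2})^{\dim N}\Lambda(\kappa^{-1}T^*_N).
$$
Since $\dim N=w\cdot d-\langle d,d\rangle$, the second formula follows.
\endproof

\subsection{Quiver description of stable pairs}\label{subsec:desc}

Let $U$ be the span of $x_1,x_2,x_3$, and put
$$
A_3=\C[x_1,x_2,x_3]\rtimes G,\qquad A_4=A_3[x_4].
$$
For $V=\bigoplus V_i\otimes\rho_i$, the space $\Hom_G(U\otimes V,V)$ is the representation space of the McKay quiver $\Gamma$. All arrows have degree one. The quiver is symmetric because $U\cong U^\vee$ as a representation of $G$.

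The $A_3$-modules form the critical locus of $\tr x_1[x_2,x_3]$, which has weight $\kappa$. In this subsection $W$ is one-dimensional and placed at the vertex $0$. Let $M^\theta_d\subset\wt N^\theta_d$ be the subscheme of $A_4$-modules. If all $\theta_i<0$, it is the Hilbert scheme that defines $I_d(y)$.

By \cite{BKR}, $\Phi(F)=R\Gamma(\mc R\otimes F)$ is an equivalence $D^b(X)\to D^b(A_4)$, and likewise for $Y$ and $A_3$. It sends $\mo_X$ to the polynomial ring $P$. It identifies the classes $(\beta,n)$ with the vectors $d\in\Z^I$ as in \eqref{var}. The function
$$
\ell(d)=\sum_{i\neq0}(d_i-d_0\delta_i)=\sum_{i\ne0}\beta_i
$$
is the degree with respect to an ample line bundle. For given $d$ we put
$$
\theta^\pm(e)=-\ell(e)\pm\varepsilon e_0,\qquad 0<\varepsilon<1/(d_0+1).
$$
Both are generic for $d$.

\begin{lem}\label{pt}
The functor $\Phi$ gives isomorphisms $P_n(X,\beta)\cong M_d^{\theta^+}$ and $\Hilb^n(X)\cong M_{n\delta}^{\theta^-}$. The same holds for $Y$ and framed $A_3$-modules.
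\end{lem}

\proof
We identify objects through $\Phi$. Coherent sheaves on $X$ have cohomology only in degrees $0$ and $1$. Hence a finite-dimensional module $V$ has only two cohomology sheaves, and there is an exact sequence of modules
$$
0\to\mc H^{-1}(V)[1]\to V\to\mc H^0(V)\to0 .
$$
The sheaf $\mc H^{-1}(V)$ has no sections, so it is pure of dimension one. If it is not zero, then $\theta^\pm(\mc H^{-1}(V)[1])>0$. A quotient of $\mo_X$ with proper support is a module, because $\mc R$ is globally generated and $H^1(\mo_X)=0$. A zero-dimensional sheaf is also a module.

Let $(V,\iota)$ be $\theta^+$-stable. By (a), $V$ is a sheaf $F$ without zero-dimensional subsheaves. The framing is a section of $F$. Its image is a module, so its cokernel is a quotient module. By (b) this cokernel has $\ell=0$, so it is zero-dimensional. Thus we have a stable pair.

Conversely, the sheaf $F$ of a stable pair is a module. An exact sequence of modules $0\to V'\to F\to V''\to0$ gives an exact sequence of sheaves
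$$
0\to\mc H^{-1}(V'')\to V'\to F\to\mc H^0(V'')\to0 .
$$
So $V'$ is pure of dimension one, which gives (a). If $\iota$ factors through $V'$, then $\mc H^0(V'')$ is zero-dimensional, which gives (b).

For $\theta^-$ and $d=n\delta$, the same sequences show that (a) means that $V$ is a zero-dimensional sheaf, and that (b) then means that the section is surjective. Finally, $\Phi$ commutes with base change, so these bijections are isomorphisms of moduli functors.
\endproof

\section{Master spaces}\label{sec:mast}

We return to the setting of \S\ref{subsec:quiv}.

\begin{prop}\label{wc}
There are rational functions $L_e$, for $e\in\N^I\setminus\{0\}$, which depend only on $\Gamma$ and the weights $t_a,t_4$, with the following property. For every $W$, and every $\theta$ generic for $d$, the integral $Z_d^\theta(y)$ is the coefficient of $p^d$ in
$$
\exp\sum_{\theta(e)<0}[y^{w\cdot e}]\,L_e\,p^e .
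$$
\end{prop}

We give the proof in the next two subsections.

\subsection{Abelianization}

Write $\wt N_d^\theta=\mathbb M\git_\theta K$, where $\mathbb M$ is the vector space of framed representations. We may assume that $\theta$ is integral and sufficiently divisible. Let $\mc L$ be the polarization, $H\subset K$ the diagonal torus, and $\mc C'$ the off-diagonal part of $\mc C$. For any representation $\phi$ of $K\times\wt T$, we claim that
\begin{equation}\label{ab}
\chi(\mathbb M\git_\theta K,\ \phi\otimes\mc L^k)=\frac1{\prod_i d_i!}\,\chi\big(\mathbb M\git_\theta H,\ \phi\otimes\mc L^k\otimes\Lambda(\mc C')\big).
\end{equation}
For $k\gg0$, both sides equal the character of $(\C[\mathbb M]\otimes\phi\otimes\mc L^k)^K$, by Serre's theorems and Weyl's integration formula. By localization, both sides are finite sums of terms (polynomial in $k$)$\cdot$(character)$^k$. Hence they agree for all $k$, and in particular for $k=0$.

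Let $S$ be the set of basis vectors of $\bigoplus V_i$. The $H$-quotient makes sense for every $\theta\in\mathbb R^S$. It is smooth if no non-empty subset of $S$ has sum zero. For such $\theta$ we put
$$
z^\theta(S)=(-t_4^{1/2})^{\langle d,d\rangle}y^{-w\cdot d/2}\,\chi\big(\mathbb M\git_\theta H,\ \Lambda(t_4\mc A\oplus y\mc B\oplus\mc C')\big).
$$
Let $\mathbb M_0$ be the space of unframed representations. If $\theta(S)=0$ and no other non-empty subset has sum zero, we put
$$
\nu^\theta(S)=-(-t_4^{1/2})^{\langle d,d\rangle}\,\chi\big(\mathbb M_0\git_\theta(H/\C^*),\ \Lambda(t_4\mc A\oplus\mc C')\big).
$$

\subsection{Residues on a wall}

Let $\theta$ be a generic point of the wall $\theta(S'')=0$, and put $S'=S\setminus S''$. Let $e',e''$ be the dimension vectors of $S',S''$. Take $\theta_\pm$ close to $\theta$ with $\pm\theta_\pm(S'')>0$.

Consider the master space $(\mathbb M\times\mathbb P^1)\git H$ for this wall \cite{Tha}. It is smooth, and it has an extra $\C^*$-action, with character $u$. The fixed locus consists of the two quotients for $\theta_\pm$ and a third component $\mc F$. The latter is the product of the framed quotient for $S'$ and the unframed quotient for $S''$. On $\mc F$, the extra torus scales the lines in $S''$ by $u$.

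The Euler characteristic of the integrand over the master space is a Laurent polynomial in $u$. We apply the localization formula and compare the limits at $u=0$ and $u=\infty$. This gives
$$
\chi(\mathbb M\git_{\theta_-}H,\ \cdot\ )-\chi(\mathbb M\git_{\theta_+}H,\ \cdot\ )=\chi\big(\mc F,\ f(\infty)-f(0)\big),
$$
where $f(u)$ is the integrand divided by $\Lambda$ of the conormal bundle of $\mc F$, provided that both limits exist.

The factors of $f$ that contain $u$ are listed below. Here $z$ stands for various equivariant line bundles on $\mc F$.
$$
\renewcommand{\arraystretch}{2}
\begin{array}{l|c|c|c}
\text{source}&\text{factor}&u\to\infty&u\to0\\ \hline
\text{arrow of $\Gamma$ from $S'$ to $S''$}&\dfrac{1-t_4z/u}{1-z/u}&1&t_4\\
\text{arrow of $\Gamma$ from $S''$ to $S'$}&\dfrac{1-t_4zu}{1-zu}&t_4&1\\
\text{pair in $S'\times S''$ over one vertex}&\dfrac{(1-zu)(1-z^{-1}u^{-1})}{(1-t_4zu)(1-t_4z^{-1}u^{-1})}&t_4^{-1}&t_4^{-1}\\
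\text{framing arrow to $S''$}&\dfrac{1-yz/u}{1-z/u}&1&y
\end{array}
$$
Since $\Gamma$ is symmetric, the first three rows together give the same constant $t_4^{-\langle e',e''\rangle}$ in both limits. This cancels the mixed term of the prefactor. We obtain
\begin{equation}\label{jump}
z^{\theta_-}(S)-z^{\theta_+}(S)=[y^{w\cdot e''}]\ \nu^\theta(S'')\ z^\theta(S').
\end{equation}

We can apply the same computation to $\nu^\theta(S)$. The last row is then absent, so the two limits coincide. Hence $\nu^\theta(S)$ is independent of $\theta$, and we write it as $\nu_d$.

We claim that
$$
z^\theta(S)=\sum_{\{S_1,\dots,S_k\}}\ \prod_{j=1}^k[y^{w\cdot e_j}]\,\nu_{e_j}.
$$
The sum is over the set partitions of $S$ with $\theta(S_j)<0$ for all $j$, and $e_j$ is the dimension vector of $S_j$. By \eqref{jump} and induction on $|S|$, the two sides have the same jumps. If $S\neq\emptyset$, both vanish when all entries of $\theta$ are positive. This proves the claim.

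By \eqref{ab} and the exponential formula, Proposition \ref{wc} follows, with $L_e=\nu_e/\prod_ie_i!$. \qed

\medskip
Take $y=t_4$, all $w_i=1$ and all $\theta_i<0$. Lemma \ref{red} shows that $[t_4^{w\cdot e}]L_e$ is a Laurent polynomial in $t_4^{1/2}$. So all $L_e$, and hence all $Z_d^\theta(y)$, can be specialized to $t_4=\kappa^{-1}$.

\section{Obstruction theories}\label{sec:obst}

In this section $M=M_d^\theta$ is one of the moduli spaces of stable pairs or subschemes in \S\ref{subsec:desc}, and $\wt N=\wt N_d^\theta$. For trivial $G$, the following description is that of \cite{KR}.

\subsection{The standard model}

Put $U_4=U\oplus\C x_4$ and $D^k=\Hom_G(\wedge^kU_4\otimes V,V)$. Then $\mathbb M=D^1\oplus V_0$. The framed $A_4$-modules form the zero scheme $\mc Z$ of
$$
\sigma(x,\iota)=x\wedge x\in D^2 .
$$
The form $\tr(\xi\wedge\eta)$ on $D^2$ is non-degenerate, symmetric and $T$-invariant, and $\sigma$ is isotropic. So $M\subset\wt N$ has the self-dual obstruction theory $T_{\wt N}\to D^2\to T^*_{\wt N}$. This is called the standard model.

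\begin{lem}\label{std}
Let $\mathbb I=[P\to V]$ be the universal complex. The obstruction theory given by $\RHom(\mathbb I,\mathbb I)_0$, with its Serre duality, is isomorphic to the standard model.
\end{lem}

\proof
The complex $\mathbb I$ is defined on the whole affine scheme $\mc Z$, equivariantly for $K\times\wt T$. So are its Serre duality and its Atiyah class (see \cite{Ku} for the latter). The complex $\RHom(\mathbb I,\mathbb I)_0$ is an iterated extension of $\RHom(V,V)$, $\RHom(P,V)[-1]$ and $\RHom(V,P)[1]$. Using the Koszul resolution of $V$, we represent it by a complex of free equivariant modules
\begin{equation}\label{cx}
D^0\to D^1\oplus V_0\to D^2\to D^3\oplus(V_0\otimes\wedge^4U_4)^\vee\to D^4,
\end{equation}
in which $D^1\to D^2$ is the derivative of $\sigma$.

Since $\mc Z$ is affine and the group is reductive, equivariant morphisms out of \eqref{cx} or its dual are given by chain maps. We grade functions by their degrees in $x$ and in $\iota$. Both gradings come from $K\times\wt T$. The generators of $D^k$ have bidegree $(k,0)$, and those of the other two summands have bidegrees $(0,1)$ and $(4,-1)$.

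An entry of the Serre pairing between generators of bidegrees $b$ and $b'$ is a function of bidegree $(4,0)-b-b'$. For generators in complementary cohomological degrees, this is either $(0,0)$ or has a negative entry. So the pairing is constant. At the origin of $\mc Z$, its restriction to $D^2$ is $\tr(\xi\wedge\eta)$, up to a non-zero scalar which we absorb into the volume form. The pairing also makes the last two maps of \eqref{cx} adjoint to the first two.

Let $\mc J$ be the ideal of $\mc Z$. The Atiyah class is a chain map to the truncated cotangent complex $\mc J/\mc J^2\to T^*_{\mathbb M}\to(D^0)^\vee$ of $[\mc Z/K]$. By bidegree, its components on $(D^0)^\vee$ and $(D^1\oplus V_0)^\vee$ are constant. At the origin they are the identity, because they express the automorphisms and first-order deformations of the pair as those of $\mathbb I$. The component on $(D^2)^\vee$ is given by quadratic forms in $x$. Their derivative is the map $D^1\to D^2$, so they equal $\sigma$ by Euler's formula.

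Restricting to the stable locus, we obtain the standard model.
\endproof

\subsection{Comparison of invariants}

\begin{prop}\label{comp}
For a suitable orientation, the invariant \eqref{defP} of $M$ equals $Z_d^\theta(y)$ at $t_4=\kappa^{-1}$.
\end{prop}

\proof
For the standard model, $\Ov$ is $K_{\wt N}^{1/2}$ times the square root Euler class of $D^2$ localized by $\sigma$; see \cite{OT} and \cite[\S1.4]{KR}. For a section of a maximal isotropic subbundle $E$, this localized class is the Koszul complex times $\pm\det E^{1/2}$.

The splitting $\wedge^2U_4=\wedge^2U\oplus(x_4\wedge U)$ gives a splitting $D^2=D'\oplus D''$ into maximal isotropic subbundles, with $D''=(t_4\mc A)^\vee$. We orient $D^2$ by $D''$. Write $\sigma=(\sigma',\sigma'')$, and let $M''\supset M$ be the zero scheme of $\sigma''=([x_4,x_a])_a$.

The $T$-fixed locus of $M''$ is proper. Indeed, a fixed point is a graded representation in which $x_1,x_2,x_3$ have degree $1$, while $x_4$ has degree $-3$ and commutes with them. So every path of positive length acts nilpotently, and the point lies over the origin of the affine quotient. We may therefore compute the invariant on $M''$.

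The sections $(\lambda\sigma',\sigma'')$, for $\lambda\in\C$, are isotropic and have their zeros in $M''$. Letting $\lambda\to0$, we see that the push-forward of $\Ov$ to $M''$ is the Koszul complex of $\sigma''$ times $\pm K_{\wt N}^{1/2}\otimes\det(t_4\mc A)^{-1/2}$. This class is $\wt T$-equivariant.

The insertion in \eqref{defP} equals $\pm\Lambda(y\mc B)\otimes\det(y\mc B)^{-1/2}$. The three square roots multiply to $t_4^{\langle d,d\rangle/2}y^{-d_0/2}$. By (F1), the invariant is the specialization of $\pm Z_d^\theta(y)$, with a sign that depends only on $d$. We remove the sign by reversing the orientation if necessary.
\endproof

\section{Loop quivers describing destabilizing modules}\label{sec:dest}

From now on $t_4=\kappa^{-1}$. In \S\ref{subsec:stab}--\ref{subsec:defo} we fix a ray in $\N^I$ that does not contain $\delta$. We choose $\theta\in\mathbb R^I$ whose zeros in $\Z^I$ are exactly the vectors proportional to this ray. An unframed module $V$ with $\theta(V)=0$ is semistable (resp.\ stable) if $\theta(V')\le0$ (resp.\ $<0$) for all non-zero proper submodules $V'$.

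\subsection{Stable modules on the wall}\label{subsec:stab}

Let $\Pi=\C[u,v]\rtimes\wh G$. It is Morita equivalent to the preprojective algebra of the affine diagram with vertices $I\sqcup J$.

If $G\subset\SU(2)$, put $f=x_3$ and $\epsilon=1$. If $G\subset\SO(3)$, let $f$ be the $\SO(3)$-invariant quadratic form. In this case let $\epsilon\in\Pi$ be the idempotent that projects onto the invariants of $-1\in\wh G$, and note that every edge of the diagram joins $I$ to $J$. In both cases $f$ is central in $A_3$, and
$$
\bar A:=A_3/(f)\cong\epsilon\Pi\epsilon .
$$

We extend $\theta$ by zero on $J$. Its kernel is a lattice of rank $|J|+1$ containing no imaginary root. So the affine roots in this kernel form a finite root system. The vertices $\alpha_j$ $(j\in J)$ are among its simple roots, and there is at most one further simple root $\alpha$.

If $\alpha$ exists, we put $\gamma=\alpha|_I$ and write $p^\gamma=Q^\beta q^n$. Let $m$ be the number of $j\in J$ with $(\alpha,\alpha_j)=-1$. The component of $\alpha$ is a star with $m$ leaves, so $m\le3$. It has $2^m$ roots that contain $\alpha$ once. If $m=3$, it also has one root that contains $\alpha$ twice. Subtracting multiples of the imaginary root, we get
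\begin{equation}\label{count}
\mu(\beta)=2^m,\qquad \mu(2\beta)=1\ \text{ if }m=3 .
\end{equation}
All other vectors on the ray have $\mu=0$. If $\alpha$ does not exist, then $\mu=0$ on the whole ray.

\begin{lem}\label{unique}
If $\alpha$ exists, there is exactly one stable $\bar A$-module $\bar M$ with $\theta(\bar M)=0$, and it has dimension vector $\gamma$. Otherwise there is none.
\end{lem}

\proof
We use the description of stable $\Pi$-modules in \cite{C} and \cite{BS}. When $\theta$ vanishes on no imaginary root, it says the following. The dimension vectors of stable modules are the positive roots in $\theta^\perp$ that are not sums of two or more such roots. For stable modules we have
$$
\dim\Ext^1_\Pi(M,M')=\dim\Hom(M,M')+\dim\Hom(M',M)-(\dim M,\dim M').
$$
So a stable module is determined by its dimension vector and has no self-extensions. The stable modules are thus the vertex modules $S_j$ $(j\in J)$ and, if $\alpha$ exists, one module $M$ of dimension $\alpha$.

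Every submodule $V'$ of $\epsilon M$ satisfies $V'=\epsilon\Pi V'$. Hence $\bar M=\epsilon M$ is stable. Conversely, let $V$ be a stable $\bar A$-module. Divide $\Pi\epsilon\otimes_{\bar A}V$ by its largest submodule killed by $\epsilon$. The result is a stable $\Pi$-module whose $\epsilon$-part is $V$. So it is $M$.
\endproof

\subsection{Self-extensions}

Assume that $\alpha$ exists. By uniqueness, $\bar M$ admits a $T$-equivariant structure. Put $E=\Ext^1_{A_3}(\bar M,\bar M)^\vee$. Serre duality gives $\Ext^2_{A_3}(\bar M,\bar M)^\vee=\kappa E^\vee$.

\begin{lem}\label{ext}
If $G\subset\SU(2)$, then $E=t_3$. If $G\subset\SO(3)$, the restriction of $E$ to the scalars is $t^2$ for $m=0$, and $(m-1)t$ for $m\ge1$.
\end{lem}

\proof
The first assertion follows from $A_3=\Pi[x_3]$ and the K\"unneth formula. For the second, we give $u$ and $v$ degree $1/2$. Then $\Ext^2_\Pi(M,M)^\vee$ has degree one.

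Put $F=\Pi\epsilon\otimes_{\bar A}\bar M$. Modules killed by $\epsilon$ are direct sums of the $S_j$, and they have no non-zero maps to $M$. This applies to $\mathrm{Tor}^{\bar A}_1(\Pi\epsilon,\bar M)$. Adjunction therefore gives
$$
\Ext^1_{\bar A}(\bar M,\bar M)=\Ext^1_\Pi(F,M),\qquad\Hom_\Pi(F,S_j)=\Ext^1_\Pi(F,S_j)=0 .
$$
Hence the kernel of $F\to M$ is $\bigoplus_j\Ext^1_\Pi(M,S_j)^\vee\otimes S_j$, and
$$
\Ext^1_{\bar A}(\bar M,\bar M)=\ker\Big(\bigoplus_{j\in J}\Ext^1_\Pi(M,S_j)\otimes\Ext^1_\Pi(S_j,M)\to\Ext^2_\Pi(M,M)\Big).
$$
There are $m$ non-zero summands, and each maps isomorphically by Serre duality.

The action of $f$ on an extension gives an exact sequence
$$
0\to\Ext^1_{\bar A}(\bar M,\bar M)\to\Ext^1_{A_3}(\bar M,\bar M)\to\End(\bar M).
$$
Since $f$ has degree two, we get $E=\max(m-1,0)\,t+c\,t^2$ with $c\in\{0,1\}$.

We find $c$ from the graded Euler forms. By the Koszul resolutions, their matrices are
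$$
C_\Pi=1+t-t^{1/2}\mathsf V,\qquad C_{A_3}=1-t\mathsf U+t^2\mathsf U-t^3 ,
$$
where $\mathsf V$ and $\mathsf U$ denote tensoring with $\C^2$ and with $U$. We have $\mathsf V^2=\mathsf U+1$, and $\mathsf V$ exchanges $I$ and $J$. Hence $C_{A_3}$ is $1-t^2$ times the Schur complement $1+t-t\mathsf V^2/(1+t)$ of the $J$-block of $C_\Pi$. This gives
$$
1-E+t^3E^\vee-t^3=(1-t^2)\Big(1+t-\frac{mt}{1+t}\Big)=1-(m-1)(t-t^2)-t^3 .
$$
Therefore $c=1$ if $m=0$, and $c=0$ otherwise.
\endproof

\subsection{Non-commutative deformations}\label{subsec:defo}

We recall the non-commutative hull of $\bar M$ from \cite{La,Se}. It consists of an algebra $R$ and an $(A_3,R)$-bimodule $\mc M$, free over $R$, with $\mc M\otimes_R\C=\bar M$. The algebra is generated by $E$. Its relations are indexed by $\kappa E^\vee$, and their quadratic parts are dual to the Yoneda product. The induced map $\Ext^k_R(\C,\C)\to\Ext^k_{A_3}(\bar M,\bar M)$ is bijective for $k\le1$ and injective for $k=2$.

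The construction is $T$-equivariant. By Lemma \ref{ext} the generators have positive degree, so we can work with graded objects in place of their completions. For degree reasons the relations are purely quadratic. Since the Serre trace is cyclic, $R$ is the Jacobi algebra of a cubic potential of weight $\kappa$, possibly zero. This potential is defined on the quiver $\Gamma_E$ with one vertex and one loop for each weight of $E$.

By d\'evissage, the functor $\mc M\otimes_R-$ on nilpotent $R$-modules is bijective on $\Hom$ and $\Ext^1$, and injective on $\Ext^2$. Hence it is an equivalence onto the category of iterated extensions of $\bar M$. For the same reason, the induced morphism of moduli stacks is \'etale at nilpotent modules.

\begin{prop}\label{loop}
On our ray, $L_d=0$ unless $\alpha$ exists and $d=k\gamma$ with $k\in\N$. In that case $L_{k\gamma}$ equals the function $L_k$ of the quiver $\Gamma_E$.
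\end{prop}

\proof
Choose a vertex $i$ in the support of the ray, and place a one-dimensional framing there. Take $d$ on the ray, and put $\theta'=\theta-\varepsilon(1,\dots,1)$ with small $\varepsilon>0$. If $d$ is a sum of vectors $e$ with $\theta'(e)<0$, then all of them lie on the ray. So $Z_d^{\theta'}(t_4)$ is the coefficient of $p^d$ in
\begin{equation}\label{ray}
\exp\sum_{e\text{ on the ray}}[t_4^{e_i}]\,L_e\,p^e .
\end{equation}

By Lemma \ref{red}, this coefficient is $(-1)^{d_i}\chi(\Crit,\Ov)$. The scheme $\Crit$ parametrizes $\theta$-semistable $A_3$-modules $V$ with a vector in $V_i$ that lies in no proper submodule with $\theta=0$. At a $T$-fixed point $V$ is graded, so $f$ is nilpotent and kills the stable factors of $V$. By Lemma \ref{unique}, $V$ is an iterated extension of $\bar M$. This proves the first assertion.

Let $d=k\gamma$, and write $V=\mc M\otimes_RV'$ with $\dim V'=k$. A vector in $V_i=\bar M_i\otimes V'$ is a map $\bar M_i^\vee\to V'$. Stability means that its image generates $V'$. Such data form a critical locus for $\Gamma_E$, with framing $W=\bar M_i^\vee$ and negative stability.

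The morphism between the two critical loci is \'etale along the $T$-fixed loci and bijective on them. So the fixed schemes are isomorphic. Under this isomorphism, both virtual cotangent classes equal
$$
\mc B-\kappa\mc B^\vee-(1-E+\kappa E^\vee-\kappa)\End(V').
$$
By (F2) the two invariants agree. The framing for $\Gamma_E$ has dimension $\gamma_i$, so comparing \eqref{ray} with Proposition \ref{wc} for $\Gamma_E$ gives $L_{k\gamma}=L_k$.
\endproof

\begin{lem}\label{weights}
The weights of $E$ are those in the list $E_\beta$. If $m=3$, they are $a=\tau$ and $b$, where $ab^2=\kappa$.
\end{lem}

\proof
By Lemma \ref{ext}, only dihedral groups with $m\neq1$ remain. In this case $\kappa$ is not the cube of a character.

The element $f$ defines a function on the moduli space of stable $A_3$-modules of dimension $\gamma$. By Lemma \ref{unique} it vanishes only at $\bar M$. So this space has dimension at most one at $\bar M$.

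If $m=3$, it follows that the potential is not zero. We can then name the two weights so that $\kappa=ab^2$. In all cases, let $\xi$ be the generator of $R$ of weight $a$, where $E=a$ if $m=0$ or $2$. The potential does not contain $\xi^3$, so $R$ has the quotient $\C[\xi]$.

We obtain an equivariant family of stable modules $\bar M_\xi$. On it, $f$ acts by a non-zero multiple of $\xi$ if $m=0$, and of $\xi^2$ if $m\ge2$. For $\xi\neq0$, the module $\bar M_\xi$ is supported on a single $G$-orbit in $\C^3\setminus\{0\}$.

Since $\gamma$ is not proportional to $\delta$, some $g\neq1$ has non-zero trace on $\bar M_\xi$. This trace equals $\sum_i\beta_i\tr\rho_i(g)$. Every such $g$ fixes a point of the support, so the family lies over the axis of $g$. On this axis $f$ has weight $\tau^2$. Therefore $a=\tau^2$ if $m=0$, and $a=\tau$ if $m\ge2$.
\endproof

\subsection{Integrals for loop quivers}

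\begin{prop}\label{sums}
For a quiver with one vertex, $\exp\sum_kL_kp^k$ equals
$$
\begin{array}{ll}
\Exp\big(p/[\kappa]\big)&\text{for no loop,}\\[1mm]
\Exp\big(h(a)\,p/[\kappa]\big)&\text{for one loop of weight }a,\\[1mm]
\Exp\big((h(a)h(b)\,p+h(a^2)\,p^2)/[\kappa]\big)&\text{for two loops of weights $a,b$ with }ab^2=\kappa .
\end{array}
$$
\end{prop}

\proof
Take $W=\C$ and $\theta<0$. By Proposition \ref{wc} and Lemma \ref{red}, we have
$$
\mathsf Z:=\sum_k(-p)^k\chi(\Crit_k,\Ov)=\exp\Big(-\sum_k[\kappa^k]L_kp^k\Big)
$$
for any potential of weight $\kappa$. An isolated reduced fixed point with virtual cotangent class $\Sigma-\kappa\Sigma^\vee$, containing no trivial weight, contributes $h(\Sigma)$. Here $h$ is extended multiplicatively. We note that $h(z)=-\kappa^{1/2}(1-z/\kappa)/(1-z)$, and we write $(z)_n=\prod_{r=0}^{n-1}(1-za^r)$.

With no loop, $\mathsf Z=1-p$. With one loop and zero potential, the $q$-binomial theorem gives
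$$
\mathsf Z=\sum_k(\kappa^{1/2}p)^k\frac{(a/\kappa)_k}{(a)_k}=\Exp(-h(a)p).
$$

Now take two loops $\xi,\eta$. By (F1) we may assume that $a$ and $b$ are independent. We use the potential $\xi\eta^2$, whose Jacobi algebra is $\C\langle\xi,\eta\rangle/(\eta^2,\ \xi\eta+\eta\xi)$. Its weight spaces are one-dimensional. So the fixed points are reduced, and their characters are
$$
V=\sum_{r=0}^{n+j-1}a^r+b\sum_{r=0}^{j-1}a^r\qquad(n,j\ge0).
$$
The virtual cotangent class is $V^\vee-\kappa V-(1-a)(1-b+b^2)VV^\vee$. Summing the geometric series, we find that it equals $\Sigma-\kappa\Sigma^\vee$ with
$$
\Sigma=\sum_{r=1}^j(a^r+b^{-1}a^{n+r})+(1-b)\sum_{r=1}^na^r .
$$
Put $c=b^{-1}$ and $x=-p$. Then $\mathsf Z=\sum_{n\ge0}k_n\varphi_n(x)$, where
\begin{equation}\label{phi}
k_n=\frac{(c^2)_n(a/c)_n}{(a)_n(c)_n},\qquad
\varphi_n(x)=x^n\sum_{j\ge0}\frac{(c^2)_j(c^3a^n)_j}{(a)_j(ca^{n+1})_j}\Big(\frac{ax^2}{c^2}\Big)^j .
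\end{equation}
We have to show that $\mathsf Z=\Exp\big(-h(a)h(b)p-(\kappa^{1/2}+\kappa^{-1/2})h(a^2)p^2\big)$. The argument of this exponential is
$$
-\frac{(1+c)(1-a/c)}{1-a}\,p+\Big(1+\frac{a/c^2-ac^2}{1-a^2}\Big)p^2 .
$$
So the assertion is the following lemma.
\endproof

\begin{lem}
With the notation \eqref{phi}, we have $\sum_{n\ge0}k_n\varphi_n(x)=F(x)$, where
$$
F(x)=\frac1{1-x}\prod_{r\ge0}\frac{(1+ca^rx)(1-c^2a^{2r+1}x^2)}{(1+c^{-1}a^{r+1}x)(1-c^{-2}a^{2r+1}x^2)} .
$$
\end{lem}

\proof
Define an operator $\mc D$ on Laurent series in $x$ by
$$
(\mc D\varphi)(a^{1/2}x)=\frac{(1-ax^2/c^2)\,\varphi(x)+c\,(1-ac^2x^2)\,\varphi(ax)}{1-ax^2},
$$
and put $s=x+x^{-1}$. For $n\in\Z$ we have
$$
\mc D\varphi_n=\lambda_n\varphi_n,\qquad s\varphi_n=\varphi_{n-1}+b_n\varphi_{n+1},
$$
where
$$
\lambda_n=a^{-n/2}+ca^{n/2},\qquad b_n=\frac{(1-c^3a^n)(1-a^{n+1}/c)}{(1-ca^n)(1-ca^{n+1})}.
$$
The first formula restates the ratio of consecutive coefficients of $\varphi_n$. The second is the recurrence of the $q$-ultraspherical polynomials \cite[\S7.4]{GR} when $c^3a^n$ is a negative power of $a$. It holds in general, because the coefficients are rational functions of $a^n$.

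Put $F_1=(1-ax^2/c^2)F(x)/\big((1-ax)(1+cx)\big)$. The product formula for $F$ gives
$$
c\,(1-ac^2x^2)F(ax)=(1-x)(c+ax)F_1 .
$$
From this we compute
$$
(\mc DF)(a^{1/2}x)=(1+c)F_1,\qquad
\big(\mc D((s-2)F)\big)(a^{1/2}x)=\Big(1+\frac ca\Big)\frac{(1-x)(1-ax)}{x}\,F_1 .
$$
Therefore
$$
\lambda_0\,\mc D\big((s-2)F\big)=\lambda_{-1}\,(s-a^{1/2}-a^{-1/2})\,\mc DF .
$$

Write $F=\sum_{n\ge0}k_n'\varphi_n$, so that $k'_0=1$, and put $k'_{-1}=0$. Taking the coefficient of $\varphi_n$ and dividing by $(a-1)a^{-n/2}$, we get
$$
\frac ca(1-a^{n+1})\,k'_{n+1}+\Big(1-\frac ca\Big)(1+ca^n)\,k'_n=(1-c^2a^{n-1})\,b_{n-1}k'_{n-1}.
$$
This determines all $k_n'$. The sequence $k_n$ satisfies the same recurrence. Indeed, after multiplication by $(1-z)/k_n$ with $z=ca^n$, the recurrence becomes the polynomial identity
$$
\frac ca(1-cz)\Big(1-\frac{az}{c^2}\Big)+\Big(1-\frac ca\Big)(1-z^2)=\Big(1-\frac{c^2z}a\Big)\Big(1-\frac zc\Big).
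$$
Hence $k_n'=k_n$.
\endproof

\section{Product formulas}\label{sec:wall}

\subsection{Contributions of the walls}

For $d\in\N^I\setminus\Z\delta$ with $p^d=Q^\beta q^n$, put $\Omega_d=\Omega_\beta$. We combine Proposition \ref{loop}, Lemma \ref{weights} and Proposition \ref{sums} with \eqref{count}. When $m=3$, the term $h(a^2)/[\kappa]$ in Proposition \ref{sums} is $\Omega_{2\gamma}$, because $\mu(2\beta)=1$ and $a=\tau$. So on every ray that does not contain $\delta$, we have
$$
\exp\sum_dL_d\,p^d=\Exp\sum_d\Omega_d\,p^d .
$$
Since $\psi_k[y^{d_0}]=[y^{kd_0}]$, this gives
\begin{equation}\label{final}
\exp\sum_d[y^{d_0}]L_d\,p^d=\Exp\sum_d[y^{d_0}]\,\Omega_d\,p^d,
\end{equation}
where the sums are again over the ray.

\subsection{Proof of Theorem \ref{main}}

By Lemma \ref{pt} and Proposition \ref{comp}, we can choose orientations so that $P_{n,\beta}(y)=Z_d^{\theta^+}(y)$. The moduli space is empty if $d\notin\N^I$. For $0\neq e\le d$, the condition $\theta^+(e)<0$ means $\ell(e)>0$. In particular it excludes the multiples of $\delta$. Proposition \ref{wc} and \eqref{final} give
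$$
Z^{\mathrm{PT}}(y,Q,q)=\Exp\sum_{d\in\N^I,\ \ell(d)>0}[y^{d_0}]\,\Omega_d\,p^d .
$$
A term is non-zero only if $n=d_0\ge1$ and $\mu(\beta)>0$. Then $\ell(d)>0$ means $\beta>0$. Conversely, every pair with $\beta>0$ and $n\ge1$ gives a vector in $\N^I$. This proves the theorem. \qed

\subsection{Proof of Theorem \ref{orb}}

It remains to find $L_{n\delta}$. Okounkov's theorem \cite[Theorem 3.3.6]{Ok} states that, for $Y'=\C^3$,
\begin{equation}\label{ok}
\sum_n\chi(\Hilb^n(Y'),\Ov)(-q)^n=\Exp\Big(-\chi(\Hilb^1(Y'),\Ov)\sum_{n\ge1}\frac{[\kappa^n]}{[\kappa]}\,q^n\Big).
\end{equation}
By localization and (F1), it holds for toric Calabi--Yau threefolds and for subtori with proper fixed loci.

The locus $Y^T$ is a disjoint union of points and smooth curves over the origin. The curves are rational, since $H^1(\mo_Y)=0$. So the deformation to the normal cone of $Y^T$ is a smooth equivariant family whose special fibre is a disjoint union of toric Calabi--Yau threefolds. The fixed loci of the relative Hilbert schemes are proper over the base. Hence both sides of \eqref{ok} are constant in the family, and \eqref{ok} holds for $Y$. For $n=1$ we have
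$$
\chi(Y,\Ov)=-\kappa^{3/2}\chi\big(Y,\Lambda(\kappa^{-1}T_Y^*)\big)=[\kappa]\,\Omega_0 .
$$

If $n\delta$ is a sum of vectors $e$ with $\theta^-(e)<0$, then all of them have $\ell(e)=0$. By \eqref{final} and Proposition \ref{loop}, such a vector has $L_e=0$ unless $e\in\Z\delta$. Hence
$$
\sum_nZ^{\theta^-}_{n\delta}(y)\,q^n=\exp\sum_{n\ge1}[y^n]L_{n\delta}\,q^n .
$$
At $y=t_4$, the left side is the series \eqref{ok} for $Y$, by Lemma \ref{red}, Lemma \ref{pt} and (F2). Since $[t_4^n]=-[\kappa^n]$, we conclude that
\begin{equation}\label{imag}
\exp\sum_{n\ge1}[y^n]L_{n\delta}\,q^n=\Exp\sum_{n\ge1}[y^n]\,\Omega_0\,q^n .
\end{equation}
By Proposition \ref{comp}, this is the series of the Hilbert schemes of points on $X$.

For the orbifold all $\theta_i$ are negative, so every ray contributes in Proposition \ref{wc}. The non-zero terms have $d_0=n\ge1$, and their curve class is $0$ or $\pm\beta$ with $\beta>0$. All these vectors lie in $\N^I$, because they are restrictions of positive affine roots. Since $\Omega_{-\beta}=\Omega_\beta$, the product of \eqref{imag} and of \eqref{final} over the remaining rays is the stated formula. \qed

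\end{document}
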